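\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cla}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\title{On the Manhattan pinball problem at low density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ray of light follows the one-way streets of the Manhattan lattice and turns whenever it meets a mirror. Each vertex independently carries a mirror with probability $p$. We prove that as $p\to0$, uniformly in $n$, the trajectory closes within distance $n$ of its starting point with probability $\min\{1,\frac{p\log n}{2\pi}\}+o(1)$. Thus the light is confined with probability tending to one on the scale $\exp((2\pi+o(1))/p)$, and the constant $2\pi$ is optimal.
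\end{abstract}

\section{Introduction}
Direct the even rows of $\Z^2$ eastwards, the odd rows westwards, the even columns northwards and the odd columns southwards. Under $\Prob_p$, each vertex independently carries a mirror with probability $p$ and is otherwise \emph{vacant}. Light follows the directed edges, going straight at vacant vertices and turning at mirrors. This is the Manhattan pinball, the classical counterpart of a quantum network of symmetry class C (see \cite{BOC,Cardy,Spencer}). Given a configuration $\omega$, let $L(\omega)$ be the trajectory through a fixed edge leaving the origin. Let $\tau$ be its number of edges, so that $L(\omega)$ is closed exactly when $\tau<\infty$.

\begin{defn}
As in \cite{Li}, $L(\omega)$ is \emph{$n$-bounded} if it is contained in $\{(x,y):|x+y-1|\le n,\ |x-y|\le n\}$. We denote this event by $\mathcal E_n$.
\end{defn}

\begin{theorem}\label{thm:main}
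As $p\to0$,
\[
\sup_{n\ge1}\Big|\Prob_p[\mathcal E_n]-\min\Big\{1,\frac{p\log n}{2\pi}\Big\}\Big|\to0
\qquad\text{and}\qquad
\sup_{t\ge1}\Big|\Prob_p[\tau\le t]-\min\Big\{1,\frac{p\log t}{4\pi}\Big\}\Big|\to0 .
\]
\end{theorem}

Bond percolation confines the light when $p>\frac12$, and Li \cite{Li} proved $\Prob_p[\mathcal E_n]\ge1-e^{-cn}$ for $p>\frac12-\varepsilon_0$ and large $n$. Later work treats cylinders \cite{LiCyl,Ryan} and finite-size criteria, which leave even $p=\frac25$ undecided \cite{GH}. Theorem \ref{thm:main} bounds the same probability at low density, far below the percolation threshold. It gives $\Prob_p[\mathcal E_n]\ge1-o(1)$ for all $n\ge e^{2\pi/p}$, together with a matching upper bound for every smaller $n$. Li records the prediction that the average diameter grows like $\exp(cp^{-2})$. By Theorem \ref{thm:main} the typical diameter is much smaller, since $p\log\operatorname{diam}L(\omega)$ converges in law to the uniform distribution on $[0,2\pi]$.

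We do not prove the conjectured exponential bound at every fixed $p>0$. The theorem leaves an event of probability $o(1)$ uncontrolled, so it does not bound the mean diameter either. For recent results on related quantum models in the plane, see \cite{LY,OAI}.

The proof is an induction on scales. We add a few mirrors to a configuration and compare the new trajectories with a random walk that moves along the old ones. Multiscale comparisons with random walks were used in high dimensions in \cite{ES,EGH}, and the grading of bad regions follows an idea from \cite{BK,SZ}. In the plane the interaction of the light with its past has to be computed to first order. The resulting recursion \eqref{eq:sigma} is a rigorous form of the weak localization correction predicted for class C \cite{SFBN,BOC}. Only classical inequalities are used without proof.

\section{Sprinkling}
Fix $\varepsilon\in(0,\frac14)$ and $\delta=\frac1{100}$. Let $N$ be large and $\Lambda=\lceil(\log N)^6\rceil$. In the end $N=1/p$. Constants $c,C>0$ may depend on $\varepsilon$, but not on $N$ or on the scale $T$ below. An event holds \emph{whp} if it fails with probability at most $e^{-c\Lambda}$. We take union bounds over $N^C$ such events without comment.

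The symmetries of the directed lattice act transitively on edges and include a rotation by a right angle. Reversing all arrows amounts to a translation by $(1,1)$, so every statement has a time-reversed version, which we mark with a star.

\begin{defn}
Fix $\omega$ and $T\ge N/2$, and put $R=\Lambda^3T$. For an edge $e$, let $e^+$ be its successor in $\omega$ and $\bar e$ the other edge with the same head. The \emph{$\omega$-distance} between edges is measured along trajectories. An \emph{$\omega$-path} is a sequence of distinct consecutive edges of a trajectory. A \emph{window} is an $\omega$-path with at most $T$ edges, and it is \emph{full} if it has $\lfloor T\rfloor$ edges. Two paths, possibly equal, \emph{share} the head of $e$ if one contains $e$ and the other contains $\bar e$.

An edge is \emph{live} if its trajectory has more than $R$ edges, and \emph{dead} otherwise. Let $r(v)$ be the length of the shortest $\omega$-path from a vertex $v$ back to $v$. It does not depend on the state of $v$. A vacant vertex is a \emph{junction} if $r(v)>R$, \emph{tiny} if $r(v)\le N^{-6}T$, and \emph{intermediate} otherwise.
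\end{defn}

If $r(v)\le s$, then the two edges into $v$ are within $\omega$-distance $s$, or one of them lies on a trajectory of length at most $s$.

At scale $T$ we measure spatial distance in units of $\sqrt{NT}$ and duration in units of $T$ steps. Edges are located at their midpoints. The measure $\mu$ gives each live edge mass $1/(NT)$. A \emph{cell} is a square of the dyadic grid whose side, in these units, lies in $(\frac12,1]$.

The \emph{walk} is the Markov chain on live edges that moves from $e$ to $e^+$, except that at a junction it \emph{jumps} to $\bar e^{\,+}$ with probability $1/T$. Its kernel $P$ is doubly stochastic. Observed at the rings of an independent geometric clock, it gives a chain $(Y_n)$ with kernel
\begin{equation}\label{eq:Q}
Q=T^{-1}\sum_{s\ge0}(1-T^{-1})^sP^s,\qquad Q-1=(T-1)(P-1)Q .
\end{equation}
Let $Q^\circ$ and $\E^\circ$ refer to the walk killed at distance $\Lambda^5$ from its start.

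Let $T_0$ be the least power of two above $2N^{1+\delta}$. The powers of two $T\ge T_0$ are called \emph{levels}. Put $m_k=N\Lambda^{-20k}$, and let $k_*<\log N$ be the least $k$ with $m_k\le N^{-3}$. The next definition involves exponents $A,B$, chosen in this order in Section \ref{sec:ren}, and $\kappa>0$, chosen in Section \ref{sec:proof}. An exponent is \emph{absolute} if it does not depend on $A$ or $B$.

\begin{defn}\label{def:good}
For $1\le k\le k_*$, a cell $S$ is \emph{$k$-good} if there are a union $H$ of at most $m_k$ windows and a set $V$ of at most $m_kT$ vertices with the following properties.
\begin{enumerate}[(G1)]
\item Every window coming within distance $\Lambda^6$ of $S$ has diameter at most $\Lambda^2$.
\item $\mu(S)\ge\kappa$.
\item Every full live window meeting $S$ and avoiding $H$ visits at least $\kappa T$ junctions.
\item Two windows avoiding $H$ share at most $\Lambda^AT/N$ junctions of $S\setminus V$.
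\item At most $\Lambda^B$ trajectories of length in $(R/2,R]$ meet $S$ and avoid $H$.
\item $Q^\circ(x,y)\ge\Lambda^{-9}\mu(y)$ for live $x$ in $S$ and live $y$ in $S$ or an adjacent cell, provided both are at $\omega$-distance more than $T$ from $H$.
\item If $T=T_0$, every window meeting $S$ shares at most $\Lambda^AT/N$ vacant vertices with any one window, and at most $\Lambda^BT/N$ with the dead trajectories.
\end{enumerate}
The cell is \emph{good}, or $(k_*+1)$-good, if this holds with $H=V=\emptyset$ and moreover
\begin{enumerate}[(G1)]\setcounter{enumi}{7}
\item $|\E^\circ_x[Y_{\Lambda+1}-Y_\Lambda]|\le N^{-\delta/4}$ for all live $x$ in $S$, and likewise for the reversed walk.
\end{enumerate}
Every cell is $0$-good.
\end{defn}

By (G1), these events depend only on the mirrors within distance $\Lambda^6+2\Lambda^2$ of $S$.

Let $I_T=[\frac1N-\frac2T,\frac1N]$. We call $(T,q)$ a \emph{reference} in either of two cases:
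\begin{itemize}
\item $T$ is a level, $q\in I_T$, and for each level $U\le T$ a cell of level $U$ is good with $\Prob_q$-probability at least $1-e^{-(\log N)^3}$;
\item $q=0$ and $|T/N-1|\le2N^{-\delta}$.
\end{itemize}
In the second case all cells are good. Indeed, windows are straight and every vertex is a junction, and (G6) follows by counting paths with a bounded number of turns. The direction after a turn is decided by the parity of the preceding flight, which gives (G8) and a variance $(1+o(1))N$ per step in each coordinate.

Given a reference, we sample $\omega$ with density $q$ on a torus whose side is a power of two, about $N^{10}$ units long. This does not affect the local events that we estimate. Displacements are lifted to the plane. A \emph{local function} is a translation covariant function of a live edge, bounded by $\Lambda^C$, which on configurations with all cells good depends only on the mirrors within distance $\Lambda^C$. Only finitely many will be used. Let $\theta_T=\Prob_q[\tau>R]$, and let $\Gamma_u$ be the centred Gaussian density with covariance $uI$. The following is proved in Appendix \ref{app}.

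\begin{prop}\label{prop:walk}
There is $c_1>0$ with the following property. For each reference there are a number $D\in[\Lambda^{-C},\Lambda^C]$ and an event holding whp such that, if this event occurs and all cells are good, the statements below and their reversals hold.
\begin{enumerate}[(a)]
\item $Q^n(x,y)\le C\Lambda^9\mu(y)/n$ for $\Lambda^{10}\le n\le N^3$. If also $n\ge N^{\delta/10}$, then
\[
Q^n(x,y)/\mu(y)=\Gamma_{Dn}(y-x)/(2\theta_T)+O(N^{-c_1}/n).
\]
\item There is $\phi(x)=x+\chi(x)$ with $|\chi|\le\Lambda^C$ and $|P\phi-\phi|\le N^{-2}/T$.
\item Let $F$ be $\chi$, $\chi^*$, $T(P|\phi|^2-|P\phi|^2)-2D$, or a local function minus its mean on live edges. Then $F$ has $\mu$-average $O(N^{-c_1})$. For $N^\delta\le n\le N$ and any start, whp the sum of $F$ over any interval of the first $nT$ steps of the walk has modulus at most $N^{-c_1}nT$.
\end{enumerate}
\end{prop}

We call $\omega$ \emph{regular} if this event occurs and all cells of all levels in $[N^{-7}T,T]$ are good. By Freedman's martingale inequality, (b) and (c) imply that whp every part of duration $s$ of the walk in (c) has diameter at most
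\begin{equation}\label{eq:diam}
C\sqrt{D\Lambda s}+N^{-c}\sqrt n .
\end{equation}
We also use Khasminskii's lemma: if a nonnegative additive functional has increments at most $a$, and mean at most $a$ from every start, then whp it is at most $\Lambda a$. Combined with (a), it shows that whp
\begin{equation}\label{eq:occ}
\text{the walk meets each disc of radius $u\ge1$ during at most $\Lambda^Cu^2$ unit time intervals,}
\end{equation}
with an absolute exponent. Whp it also jumps at most $\Lambda$ times in each unit interval.

Now add a mirror at each vacant vertex independently with probability $1/T$. These vertices are the \emph{flips}. The resulting configuration $\omega'$ has law $\Prob_p$, where
\begin{equation}\label{eq:p}
1-p=(1-q)(1-1/T).
\end{equation}
Let $\omega''$ be obtained by adding only the flips that are not tiny. To each tiny vertex we attach a \emph{loop}, namely a return path of length $r(v)$. A tiny flip is an \emph{accident} if its loop passes through another flip.

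\begin{lemma}\label{lem:tiny}
In a given disc of radius $N$ there is no accident with probability $1-O(N^{-3})$, and whp the following hold.
\begin{enumerate}[(a)]
\item There are at most $\Lambda$ accidents. Between accidents, the trajectories of $\omega'$ and $\omega''$ differ by inserting and removing loops of total length at most $N^{-2}T$.
\item At most $N^{-2}T$ tiny vertices have a flip on their loop.
\item Every $\omega''$-path of at most $T$ edges is a union of at most $3\Lambda$ windows of $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The disc contains $O(N^3)$ flips in mean and whp. The mean number of other flips within $\omega$-distance $N^{-6}T$ of a vertex is $O(N^{-6})$. This gives the first assertion and (b). If there are more than $\Lambda$ accidents, then $j\asymp\Lambda$ flips can be grouped into at most $j/2$ stars of such close pairs. This has probability at most $(CjN^{-3})^{j/2}$. The loops of the other tiny flips are edge-disjoint paths of $\omega$, $\omega'$ and $\omega''$ alike, and each of these flips only attaches or detaches its loop. This proves (a). For (c), sum over the first flip on the path. The number of new flips in the next $T$ steps is dominated by a binomial variable of mean at most $1$, and each flip is used at most twice.
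\end{proof}

\section{Renormalization}\label{sec:ren}
We show that sprinkling reproduces good cells at a higher level, and improves the grade of an isolated defect.

\begin{defn}
For $0\le k\le k_*$, we say that $\omega$ has \emph{grade $k$} if all its cells of levels in $[N^{-7}T,T]$ are $k$-good and it agrees with a regular configuration $\tilde\omega$ outside a square of side $3\Lambda^6$. Let $Z$ be the concentric square of side $\Lambda^7$, and let $2Z,3Z$ be its dilates.
\end{defn}

Cells not contained in $Z$ are good, and outside $Z$ the walks of $\omega$ and $\tilde\omega$ coincide. We collect the exceptional sets as follows.
\begin{itemize}
\item If $k=0$, then $\overline H$ consists of the live edges within $\omega$-distance $T$ of an edge in $Z$, and $\overline V$ consists of all vertices in $2Z$.
\item If $0<k<k_*$, then $\overline H$ consists of the edges within $\omega$-distance $T$ of the sets $H$ of the cells of level $T$ in $Z$. The set $\overline V$ consists of, for each level $U\in[N^{-7}T,T]$ and each of its cells in $Z$, the set $V$ and the heads of the edges within $\omega$-distance $\Lambda^3U$ of $H$.
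\item If $k=k_*$, then $\overline H=\overline V=\emptyset$.
\end{itemize}
In every case $\overline H$ is a disjoint union of at most $\Lambda^{18}m_k$ windows, the heads of its edges lie in $\overline V\subset2Z$, and $|\overline V|\le\Lambda^{18}m_kT$.

\begin{lemma}\label{lem:share}
Let $\omega$ have grade $k$. Count only vacant vertices that are neither tiny nor in $\overline V$.
\begin{enumerate}[(a)]
\item Two windows share at most $\Lambda^CT/N$ vertices, with $C$ independent of $B$.
\item A window shares at most $\Lambda^CT/N$ vertices with the dead trajectories.
\item Let $\omega$ be regular and $J=(\max\{\Lambda^3T_0,N^{-6}T\},R]$. Each cell contains at most $\Lambda^CT$ edges on trajectories of length in $J$, and at most $\Lambda^CT$ vertices with $r(v)\in J$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the choice of $\overline V$, conditions (G4), (G5) and (G7) apply to all the vertices counted. The only exception is $k=k_*$, where there are no exceptional windows and fewer than $T/N$ exceptional vertices.

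For junctions, (a) follows from (G1) and (G4). A vertex with $\Lambda^3U<r(v)\le2\Lambda^3U$ is a junction of level $U$. Cut both windows into windows of level $U$. Either the two edges into $v$ are within $\omega$-distance $2\Lambda^3U$, or one of the given windows lies on a trajectory that short. So at most $C\Lambda^3T/U$ pairs contribute, each at most $C\Lambda^{A+4}U/N$. Sum over $U$, and use (G7) in the same way for $r(v)\le\Lambda^3T_0$.

For (b), a window of level $U$ meets at most $C\Lambda^{B+4}$ trajectories of length in $(\Lambda^3U/2,\Lambda^3U]$, and by the proof of (a) it shares at most $\Lambda^CU/N$ vertices with each. Sum again, using (G7) for the shortest trajectories. Part (c) follows from (G5) and the count in (a).
\end{proof}

We now explore $\omega''$. Reveal the flips in $\overline V$, and independently mark each edge with head in $\overline V$ with probability $1/T$. A \emph{cut} is a marked edge, an edge into a flip in $\overline V$, or the first edge of one of the windows of $\overline H$. A \emph{run} follows $\omega''$ from a \emph{start} until a stopping time. It stops at the latest on reaching a cut, $\overline H$ or an edge already traversed. Starts may depend on earlier runs.

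Suppose that $j$ runs are explored, and fix $\rho$ with $2R+30(j+\Lambda)\Lambda T\le\rho\le\Lambda^CT$. Whenever the current edge $e$ has a head that is vacant in $\omega$, not tiny and not in $\overline V$, toss a coin with success probability $1/T$. At a new vertex the toss decides whether there is a flip, in which case the next edge $\bar e^{\,+}$ is called a \emph{landing}. At an old vertex the recorded state is used, and a second passage through a flip is a \emph{forced turn}. A success is a \emph{coincidence} if $\bar e$ is dead or within $\omega$-distance $\rho$ of a traversed edge.

Turns at flips and coincidences divide the runs into \emph{stretches}. A stretch is \emph{clean} if it begins with a landing that is not due to a coincidence. On live edges, a run moves as the walk of $\omega$ driven by the same tosses and marks, except at coincidences and forced turns.

\begin{lemma}\label{lem:run}
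Explore $j\le\Lambda^C$ runs of total duration at most $n$, where $1\le n\le N^{1-c}$. Whp:
\begin{enumerate}[(a)]
\item There are at most $\Lambda$ coincidences and $C(j+\Lambda)$ stretches that are not clean. A clean stretch stays at $\omega$-distance more than $R$ from all earlier edges and does not end in a forced turn. An $\omega$-path of traversed live edges has length at most $10(j+\Lambda)\Lambda T$.
\item The runs split at stopping times into at most $\Lambda^C$ pieces of the walk of $\tilde\omega$ and a remainder of at most $\Lambda^C$ windows. If they avoid $3Z$, there are at most $C(j+\Lambda)$ pieces. They are covered by $\Lambda^Cn$ windows, at most $\Lambda^C$ of which meet any cell. These exponents depend only on the exponent of $j$.
\item The conditional probabilities of a coincidence, summed over all steps, total at most $\Lambda^Cn/N$. Those of a success with $\bar e$ within $\omega$-distance $\rho$ of a given edge total at most $\Lambda^C/N$, with $C$ independent of $B$.
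\end{enumerate}
\end{lemma}
\begin{proof}
Stop the exploration just before coincidence number $\Lambda+1$. Once (c) is proved for the stopped exploration, whp this stop never occurs.

(a) By (G3), whp every live $\omega$-path of $\Lambda T$ edges outside $\overline H$ contains a flipped junction. So a clean stretch is shorter than $\Lambda T$ and stays far from earlier edges. Each edge into a revealed flip is traversed or has a traversed $\omega$-successor, so a clean stretch cannot end in a forced turn.

Call a maximal $\omega$-path of traversed edges an interval, and call starts and landings origins. An interval that is not a whole trajectory begins at an origin. Let $f$ be the number of forced turns. Intervals pass through flips at most $2f+2j$ times in their interiors, so live intervals have length at most $(2f+2j+1)\Lambda T$. After a forced turn, the landing of that flip is no longer the first edge of its interval. As long as intervals are shorter than $\rho$, every origin in an interval other than the earliest is a start or is due to a coincidence. On a dead trajectory this holds for the earliest too. A live trajectory that has been completely traversed passes through flips at least four times. Hence $f\le j+\Lambda+(2f+2j)/4$, that is, $f\le3j+2\Lambda$. By induction on time the intervals do stay shorter than $\rho$, and (a) follows.

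(b) By (a), the runs consist of $C(j+\Lambda)$ pieces of the walk of $\omega$ avoiding $\overline H$, and of at most as many dead stretches. If $k=0$, these pieces avoid $Z$. If $k\ge1$, apply Lemma \ref{lem:nash} to the live edges outside $\overline H$. With Khasminskii's lemma it shows that whp at most $\Lambda^C$ of the $Q$-steps of a piece begin in $3Z$. Put these in the remainder. Whp the other steps avoid $Z$. The covering statement follows from \eqref{eq:occ}.

(c) By (b), at most $\Lambda^C$ windows are needed to cover the edges near any one cell that lie within $\omega$-distance $\rho$ of traversed edges. Apply Lemma \ref{lem:share} to each window of the runs. For the second bound only $\Lambda^C$ pairs of windows matter, and Lemma \ref{lem:share}(a) suffices.
\end{proof}

Fix a level $T'=M^2T$ with $N^\delta\le M^2\le N^{3\delta}$. The \emph{probe} of an edge is its $\omega''$-trajectory, followed for duration $\Lambda^4M^2$ in both directions and, if $k<k_*$, stopped on reaching $3Z$. A \emph{hopping probe} is followed forwards only, and moves from $e$ to $\bar e^{\,+}$ with probability $1/T'$ at each unflipped junction of $\omega$. An \emph{ideal} probe uses the walk of $\omega$ and its reversal in place of $\omega''$.

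\begin{lemma}\label{lem:sample}
Explore at most two runs of duration at most $M^2$. Let them determine a measure $\nu$ on live edges, of bounded mass and with $\nu(W)\le N^{-9/10}$ for all windows $W$, and a function $\Psi$ of a probe with $|\Psi|\le1$. Whp the $\nu$-integral of $\Psi$, averaged over hops if there are any, is within $N^{-\delta/3}$ of its mean for ideal probes. This remains true if we discard the probes that meet an accident, repeat an edge or use an edge of the given runs.
\end{lemma}
\begin{proof}
Normalize $\nu$ to have mass at most one, and let the missing mass give $\Psi=0$. Sample $\lceil N^\delta\rceil$ edges independently and explore their probes in turn, counting hops as successes. Whp everything traversed is covered by $N^{5\delta}$ windows. By the assumption on $\nu$ and Lemma \ref{lem:share}, with conditional probability $1-O(N^{-1/2})$ the next probe starts at $\omega$-distance more than $\rho$ from all traversed edges and has no coincidence. It then equals the ideal probe. Azuma's inequality compares the empirical mean with the ideal mean, and Hoeffding's inequality, given $\omega''$, compares it with the $\nu$-integral. Finally, a probe that meets an accident starts in, or hops into, a set covered by $N^{5\delta}$ windows.
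\end{proof}

\begin{prop}\label{prop:step}
Suppose $\frac12\le D\le2$ and $\Prob_q[r(v)>N^\delta T]\ge10\kappa$. If $\omega$ has grade $k\le k_*$, then a given cell $S'$ of level $T'$ is $(k+1)$-good for $\omega'$ with conditional probability at least $1-e^{-(\log N)^4/2}$.
\end{prop}
\begin{proof}
We keep the units of scale $T$, work within distance $N$ of $S'$, and use the word \emph{new} for notions relative to $\omega'$ and $T'$. Choose a net of $N^C$ edges meeting every $\omega$-path of length $T/\Lambda^2$. By Lemma \ref{lem:tiny}(c), every $\omega''$-path outside $\overline H$ and free of cuts is, apart from at most $T$ edges at each end, a run that starts in the net and whose length is a multiple of $\lfloor T\rfloor$. Only $N^C$ such runs are relevant, so we may apply the preceding lemmas to all of them and to all pairs.

Whp there are at most $C(\Lambda^{18}m_k+\Lambda)$ cuts. Consider the new windows whose corresponding $\omega''$-paths contain more than $\Lambda^{40}$ cuts. A maximal disjoint family shows that they are covered by a union $H'$ of at most $m_{k+1}$ new windows. Put $V'=\overline V$, so that $|V'|\le m_{k+1}T'$. Both sets are empty if $k=k_*$. Up to $N^{-2}T$ edges,
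\begin{equation}\label{eq:dec}
\text{a new window avoiding $H'$ consists of at most $2\Lambda^{40}$ runs and $\Lambda^C$ windows of $\omega$.}
\end{equation}
In particular the number of its walk pieces is at most an absolute power of $\Lambda$.

\begin{cla}
Whp (G1) and (G4) hold.
\end{cla}
\begin{proof}
Between visits to $3Z$ there are no cuts, so an $\omega'$-path consists of $C\Lambda$ runs and hence of $C\Lambda^2$ walk pieces. By \eqref{eq:diam} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:newdiam}
\text{every $\omega'$-path of duration $s\in[\Lambda^{-4}M^2,M^2]$ has diameter at most $\Lambda^2\sqrt s$.}
\end{equation}
This gives (G1).

Two new windows that share a new junction are edge-disjoint. Explore a run $\gamma$ of the first and then a run of the second. Let $F$ be the indicator of the edges $\bar e$ such that $e$ is in a walk piece of $\gamma$ and its head is a junction. Then $\mu(F)\le M^2/N$, and $QF\le\Lambda^C/N$ by (G4) for $\tilde\omega$ and \eqref{eq:occ}. Proposition \ref{prop:walk}(a) gives
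\[
\sum_{n=1}^{2M^2}Q^nF\le\frac{\Lambda^C}N+C\Lambda^9(\log N)\frac{M^2}N\le\Lambda^{10}\frac{M^2}N .
\]
So whp each walk piece of the second run shares at most $\Lambda^{12}T'/N$ junctions with the walk pieces of $\gamma$.

By Lemma \ref{lem:run}(a), a shared intermediate vertex lies on a stretch that is not clean. These stretches and all remainders form $\Lambda^C$ windows. By Lemma \ref{lem:share}(a) they contribute at most $\Lambda^CT/N\le T'/N$ vertices outside $V'$. Tiny vertices are handled by Lemma \ref{lem:tiny}(b). Thus (G4) holds with an absolute exponent. We take $A$ larger than this exponent and the one found for (G7) below.
\end{proof}

\begin{cla}
(G5) and (G7) fail with probability at most $N^Ce^{-(\log N)^4}$.
\end{cla}
\begin{proof}
Take $j=\Lambda^{45}$ and $\rho=\Lambda^{47}T$. Let $\mathcal A$ be the set of edges $y$ within distance $\Lambda^6M$ of $S'$ such that:
\begin{itemize}
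\item $y$ is at distance at least $\sqrt M$ from $Z$, its $\omega$-trajectory is longer than $\rho$, and its tail is not a flip;
\item its $\omega''$-trajectory is closed, has duration at most $2\Lambda^3M^2$, and has at most $\Lambda^{44}$ cuts.
\end{itemize}
By \eqref{eq:dec}, \eqref{eq:occ} and Proposition \ref{prop:walk}(c), every trajectory counted in (G5) contains at least $T'$ edges of $\mathcal A$, apart from the at most $2\Lambda$ trajectories that meet an accident.

Sample $h=\lceil(\log N)^4\rceil$ uniform edges of this region and explore their trajectories in turn, within the stated limits on duration and cuts. A sample $y$ falls within $\omega$-distance $\rho$ of an edge already traversed with probability at most $\Lambda^C/N$. Otherwise, $y\in\mathcal A$ requires that the $\omega$-predecessor of $y$ be traversed. Its interval then begins within $\omega$-distance $\rho$ before $y$. It begins at a landing, because restarts after cuts are near $Z$. By Lemma \ref{lem:run}(c) this has probability at most $\Lambda^C/N$.

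Hence the proportion of edges in $\mathcal A$ has $h$-th moment at most $(\Lambda^C/N)^h+e^{-c\Lambda}$. Markov's inequality gives $|\mathcal A|\le\Lambda^CT'$ except with probability $2e^{-h}$. The exponent does not depend on $B$, and we take $B$ larger.

If $T'=T_0$, then $q=0$ and the windows of $\omega$ are straight. Two of them cross at most once, so the covering in Lemma \ref{lem:run}(b) gives the first bound in (G7) with an absolute exponent. For the second, explore the new window first, and repeat the moment bound with $y=\bar e^{\,+}$, choosing each edge $e$ of the window with vacant head with probability $1/T'$. The same covering shows that $y$ is within $\omega$-distance $\rho$ of a traversed edge with probability at most $\Lambda^C/N$.
\end{proof}

\begin{cla}\label{cla:mix}
Whp (G2), (G3) and (G6) hold.
\end{cla}
\begin{proof}
Put $d=M\Lambda^{-C_2}$. An edge is \emph{usable} if its head is an unflipped junction at distance at least $d$ from $Z$. For large $C_2$, \eqref{eq:dec}, \eqref{eq:occ} and Proposition \ref{prop:walk}(c) show that a proportion at least $4\kappa$ of the edges is usable in every new window of length at least $\Lambda^{-4}T'$ that avoids $H'$.

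Proposition \ref{prop:walk}(a) gives, for the walk of $\tilde\omega$,
\begin{equation}\label{eq:green}
\begin{aligned}
\sum_{n\le\Lambda^5M^2}Q^n(x,y)&\le C(\log\Lambda)\mu(y)&&\text{if }|x-y|\ge d/2,\\
\sum_{n\le M^2/4}Q^n(x,y)&\ge c\mu(y)&&\text{if }|x-y|\le20M .
\end{aligned}
\end{equation}
The second sum is at least $c(\log N)\mu(y)$ if $|x-y|\le\Lambda^8$. By the strong Markov property, an ideal probe starting at distance at least $d$ from $Z$ therefore reaches $3Z$ with probability at most $C\log\Lambda/\log N=o(1)$.

Call a probe successful if it avoids $3Z$ and is not discarded in Lemma \ref{lem:sample}. Its initial edge is then live in $\omega'$. Apply that lemma to $M^{-2}\mu$ restricted to $S'$, whose mass is at least $4\kappa$ by \eqref{eq:lln}. This gives (G2).

Next let $\nu$ put mass $1/T'$ on $\bar e$ for each usable edge $e$ of a run. The condition on $\nu$ holds by Lemmas \ref{lem:share} and \ref{lem:run}. If $e$ is live in $\omega'$ and the probe of $\bar e$ is successful, then the head of $e$ is a new junction. Summing over the runs in \eqref{eq:dec} gives (G3).

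Let $x,y$ be as in (G6). Take a run among the $\Lambda^{-4}T'$ edges after $x$ and a run among the $\Lambda^{-4}T'$ edges before $y$. Let $\mathcal U,\mathcal U'$ be their sets of usable edges. By \eqref{eq:newdiam} these are within distance $20M$ of each other. For the probe of $\bar e$ with $e\in\mathcal U$, count the visits to $\{\bar e':e'\in\mathcal U'\}$ in its first $T'/2$ steps.

By \eqref{eq:green} the mean count for the unstopped walk is at least $c|\mathcal U'|/N$. Walks that reach $3Z$ before the visit contribute at most $C(\log\Lambda)^2|\mathcal U'|/(N\log N)$. Those that reach it afterwards, or in the reverse direction, contribute a fraction $o(1)$. As in the proof of (G4), we may truncate the count at $\Lambda^{12}T'/N$ and apply Lemma \ref{lem:sample}. For a successful probe, the heads of $e$ and $e'$ are both new junctions.

Summing over pairs of runs, we obtain at least $c\Lambda^{-8}T'^2/N$ routes from $x$ to $y$ with two jumps and at most $3T'$ steps. Each contributes at least $cT'^{-3}$ to the new kernel $Q^\circ(x,y)$. Since the new mass of $y$ is $1/(NT')$, (G6) follows.
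\end{proof}

\begin{cla}
If $k=k_*$, then whp (G8) holds.
\end{cla}
\begin{proof}
Probes are now never stopped. So the proof of (G3), together with Lemmas \ref{lem:tiny} and \ref{lem:share}, shows that along each new live window the new junctions and the unflipped junctions of $\omega$ differ in at most $\Lambda^CN^{-\delta/3}T'$ places. For duration $\Lambda^2M^2$, and until an accident is met, the new walk can thus be coupled to the hopping probe with failure probability $\Lambda^CN^{-\delta/3}$.

Along an ideal hopping probe, $\phi$ is a martingale up to a total error $\Lambda^C$. This error comes from the hops and from the steps near $Z$, which are bounded as in Lemma \ref{lem:run}(b). The mean displacement between two rings of the new clock is therefore at most $\Lambda^C/M$ in new units. Let $b_i(z)$ be the mean of $Y_{i+1}-Y_i$ for the new walk from $z$, killed as in (G8). Lemma \ref{lem:sample} now gives, for every live $\omega'$-path of at most $\Lambda^2T'$ edges and every $i\le\Lambda$,
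\[
\Big|\frac1{T'}\sum_e b_i(\bar e^{\,+})\Big|\le\Lambda^CN^{-\delta/3},
\]
where the sum is over the edges of the path whose heads are new junctions.

By (G3), whp the new walk from $x$ jumps before the $\Lambda$-th ring. Decompose according to the first jump and the number of rings before it. This expresses the mean in (G8) through the sums above, with weights. Each weight is the product of a monotone and a unimodal sequence in $[0,1]$, so summation by parts gives the bound $\Lambda^CN^{-\delta/3}\le N^{-\delta/4}$. The reversed walk is treated identically.
\end{proof}
The four claims prove the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Let $(X_s)_{s\in\Z}$ be the successive edges of the trajectory. Under $\Prob_p$, in lattice units, define
\begin{gather*}
\theta(t)=\Prob_p[\tau>t],\qquad\beta(t)=\Prob_p[r(v)>t],\qquad m(s)=\E_p\big[\min\{|X_s-X_0|^2,N^2s\};\tau>s\big],\\
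\overline m(t)=\frac1t\sum_{t\le s<2t}m(s),\qquad\sigma(t)=\frac{\overline m(2t)-\overline m(t)}{3Nt}.
\end{gather*}
The quantity $\sigma$ plays the role of a conductivity. Put $\eta=\min\{c_1,\delta\}/4$.

\begin{prop}\label{prop:flow}
Let $(T,q)$ be a reference, let $p$ be given by \eqref{eq:p}, and let $N^\delta\le t/T\le N^{1-\eta}$. Then
\begin{equation}\label{eq:crude}
\sigma(t)=\theta_TD+O(N^{-c}),\quad\theta(t)=\theta_T+O(N^{-c}),\quad\beta(t)=\Prob_q[r(v)>R]+O(N^{-c}).
\end{equation}
If moreover $T\ge N^9$ and $t/T\ge N^{1-\eta}/2$, then with $\alpha=\frac{\log2}{4\pi N}$,
\begin{align}
\sigma(2t)&=\sigma(t)-\alpha+O(N^{-1-c}),\label{eq:sigma}\\
\theta(2t)&=\theta(t)\big(1-\alpha/\sigma(t)\big)+O(N^{-1-c}),\label{eq:theta}\\
\beta(2t)&\ge\beta(t)\big(1-4\alpha/\sigma(t)\big)-O(N^{-1-c}).\label{eq:beta}
\end{align}
\end{prop}
\begin{proof}
We may fix a regular $\omega$. It has grade $k_*$, so there are no cuts. We return to the units of scale $T$ and put $n=t/T$. Let $X$ be the $\omega''$-trajectory of a uniform edge of the torus, which is a stationary sequence. By Lemma \ref{lem:tiny}, replacing $\omega'$ by $\omega''$ shifts times by at most $N^{-2}T$ outside an event of probability $O(N^{-3})$, and so changes $\overline m$ by $O(1/N)$. By Lemma \ref{lem:run} and \eqref{eq:diam}, whp displacements are at most $\Lambda^C\sqrt n$, so the truncation in $m$ may be dropped.

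When we study returns to a vertex $v$, we take $\rho=3R$ and regard the edges at $v$ as traversed in the definition of a coincidence. A run from a live edge has no coincidence with probability $1-\Lambda^Cn/N$. It then equals the walk and does not close, nor does it return to its initial vertex if that is a junction. Applied with $q=0$, this gives $\Prob_p[r(v)\le\Lambda^3T_0]\le N^{-1/2}$ for $p\in I_{T_0}$. Together with Lemma \ref{lem:share}(c), it follows that the intermediate vertices, and the dead edges on trajectories longer than $N^{-6}T$, have mean density $O(N^{-1/2})$. Proposition \ref{prop:walk}(b) and (c) now give \eqref{eq:crude}.

From now on $T\ge N^9$ and $n\asymp N^{1-\eta}$. The density just mentioned is then at most $\Lambda^C/N$. Put
\[
h(s)=\frac{\log(2s/t)}{4\pi\theta_TDN},\qquad t/2\le s\le8t .
\]

\begin{cla}\label{cla:return}
Follow $\omega''$ for $8t$ steps from an edge leaving $v$.
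\begin{enumerate}[(a)]
\item Let $v$ be a junction, and after a return to $v$ continue along the other outgoing edge. A return has probability at most $\Lambda^C/N$. For each incoming edge, the first return uses that edge at a time in $(t/2,s]$ with probability $h(s)+O(N^{-1-c})$. Two returns have probability $O(N^{-1-c})$, and so does a first return after $t/2$ together with any departure from the rule of the walk. The same holds for the return to a live starting edge.
\item For any $v$ in either state, whp the first $t/2$ steps are such that, with conditional probability $1-O(N^{-c})$, there is no return to $v$ and no departure from the rule of the walk during $[2t/3,8t]$. Here the run is stopped if it closes.
\end{enumerate}
\end{cla}
\begin{proof}
By Lemma \ref{lem:run}, with conditional probability $1-\Lambda^CN^{-\eta}$ there is no coincidence after time $t/2$. Then a clean stretch begins within duration $\Lambda^5$, and all later stretches are clean. This proves (b).

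Call a coincidence special if $\bar e$ is within $\omega$-distance $\rho$ of $v$. Live intervals have length at most $\rho_1=C\Lambda^2T\ll R$. Since $r(v)>R$, each return in (a) needs its own landing within $\rho_1$ edges before $v$, and hence a special coincidence. By Lemma \ref{lem:run}(c), a special coincidence has probability at most $\Lambda^C/N$, and a special one together with any other has probability at most $\Lambda^CN^{-1-\eta}$. The same bounds hold for the walk.

Suppose there is a return after $t/2$ and only one coincidence, at a vertex $u$. If $u$ had been visited before or were intermediate, or if a forced turn occurred, there would be another landing within $\omega$-distance $R+2\rho_1$ of $v$. That would be a second coincidence. So the run and the walk agree.

Up to $O(N^{-1-c})$, the probability in (a) is therefore the mean number of visits of the walk to the given edge during $(t/2,s]$. By Proposition \ref{prop:walk}(a) and concentration of the clock, this is
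\[
T\sum_{n/2<i\le s/T}\frac1{NT}\cdot\frac1{2\theta_T}\cdot\frac1{2\pi Di}+O(N^{-1-c})=h(s)+O(N^{-1-c}).
\]
A live edge is treated as a junction with one incoming and one outgoing edge.
\end{proof}

Since $h(2t)-h(t)=\alpha/(\theta_TD)$, the claim and \eqref{eq:crude} give \eqref{eq:theta} and \eqref{eq:beta}. Dead edges and intermediate vertices contribute $O(N^{-1-c})$ by part (b).

It remains to prove \eqref{eq:sigma}. Extend $\phi$ and $\phi^*$ to each dead trajectory as the position of one of its edges, and put $\psi=\phi-\phi^*=\chi-\chi^*$. Write $\phi_s=\phi(X_s)$, and similarly for other functions. Put $\Delta=\phi_1-\phi_0$ and $\E_s[\,\cdot\,]=\E[\,\cdot\,;\tau>s]$.

Let $v$ be the head of $X_0$, and let $f$ indicate that $v$ is a flip. Put $g=\phi(\bar X_0^{\,+})-\phi(X_0^+)$ if $v$ is vacant in $\omega$ and not tiny, and $g=0$ otherwise. Then $\Delta=\xi+(f-1/T)g$, where $\xi$ depends only on $X_0$. We have $|\xi|\le\Lambda^C/T$ if $v$ is intermediate and $|\xi|\le N^{-2}/T$ otherwise. For any random vector $G$, conditionally on $X_0$,
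\begin{equation}\label{eq:ibp}
\E[\Delta\cdot G]=\xi\cdot\E G+\frac1T\Big(1-\frac1T\Big)\,g\cdot\big(\E[G\mid f=1]-\E[G\mid f=0]\big).
\end{equation}
If $G$ is a function of the past of $X$, it depends on $f$ only when the reversed run from $X_0$ returns to $v$.

Let $F$ be $\chi$ or $\chi^*$. By Proposition \ref{prop:walk}(c) and Lemma \ref{lem:run}, whp
\begin{equation}\label{eq:avg}
\Big|\sum_{s\in I,\ s<\tau}F_{\pm s}\Big|\le\Lambda^CN^{-c_1}t\qquad\text{for all intervals }I\subset[0,8t].
\end{equation}
Both the density of intermediate vertices and the probability of returning to a junction are at most $\Lambda^C/N$. So \eqref{eq:ibp} gives
\begin{equation}\label{eq:cross}
\sum_{s\in I}\E_s[\Delta\cdot F_{-s}]=O(nN^{-1-c}).
\end{equation}

\begin{cla}\label{cla:cancel}
Let $G_s=\psi_0\mathbf 1_{\tau>s}+\phi^*_0-\phi^*_{-\min\{s,\tau\}}$. For $t\le s\le8t$,
\[
T\,\E[\Delta\cdot(G_s-G_t)]=O(N^{-1-c}).
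\]
\end{cla}
\begin{proof}
Along the reversed run, $\phi^*$ is a martingale apart from a negligible drift and the departures from the rule of the walk. Whp these departures change it by at most $\Lambda^C$ in total. By Claim \ref{cla:return}(b), the conditional mean of $G_s-G_t$ given $f$ and the first $t/2$ steps is therefore $O(N^{-c})$. In \eqref{eq:ibp} this settles the term with $\xi$, the intermediate vertices, and the returns to a junction before time $t/2$. Indeed each of these carries a further factor $\Lambda^C/N$.

Suppose now that $v$ is a junction and that the reversed run first returns at a time in $(t/2,s]$. For one value of $f$ the trajectory closes, and $G_s=0$. For the other it continues from $\bar X_0$, and $G_s$ has conditional mean $\phi(X_0)-\phi^*(\bar X_0)$, up to errors of total weight $O(N^{-1-c})$. The closing value is $f=0$ if the return is through $X_0^+$, and $f=1$ if it is through $\bar X_0^{\,+}$. So the two kinds of return enter \eqref{eq:ibp} with opposite signs. By Claim \ref{cla:return}(a) their probabilities agree up to $O(N^{-1-c})$, and they cancel. The same holds with $t$ in place of $s$.
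\end{proof}

Let $\Phi(s)=\E_s|\phi_s-\phi_0|^2$. The displacement vanishes when the trajectory closes, so stationarity gives
\[
\Phi(s+1)-\Phi(s)=\E_s|\Delta|^2+2\E[\Delta\cdot G_s]-2\E_s[\Delta\cdot\psi_{-s}].
\]
By Proposition \ref{prop:walk}(c), $T\,\E|\Delta|^2=2\theta_TD+O(N^{-c})$. Claim \ref{cla:return} then gives
\[
T\big(\E_t|\Delta|^2-\E_s|\Delta|^2\big)=2\theta_TD\,\big(h(s)-h(t)\big)+O(N^{-1-c})=\frac{\log(s/t)}{2\pi N}+O(N^{-1-c}).
\]
With \eqref{eq:cross} and Claim \ref{cla:cancel} we obtain, for some $a$ independent of $s\in[t,8t]$,
\begin{equation}\label{eq:Phi}
\Phi(s)=\Phi(t)+\frac2T\int_t^s\Big(a-\frac{\log(u/t)}{4\pi N}\Big)\,du+O(nN^{-1-c}).
\end{equation}

Finally, $X_s-X_0=(\phi_s-\phi_0)-(\chi_s-\chi_0)$. So $m(s)-\Phi(s)$ is a fixed linear combination of the terms
\[
\E_s[\chi_0\cdot(\phi_s-\phi_0)],\qquad\E_s[\chi_s\cdot(\phi^*_s-\phi^*_0)],\qquad\E_s[F_0\cdot F'_0],\qquad\E_s[F_0\cdot F'_s],
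\]
with $F,F'\in\{\chi,\chi^*\}$. On $[t,8t]$ the first two are constant up to $O(nN^{-1-c})$, by \eqref{eq:cross} and its reversal. The third varies by at most $\Lambda^C/N$. By \eqref{eq:avg}, the time averages of the fourth are at most $\Lambda^CN^{-c_1}$, which is $O(nN^{-1-c})$ by the choice of $\eta$. Hence $\sigma(t)$ and $\sigma(2t)$ may be computed from \eqref{eq:Phi}. Doubling $t$ shifts the logarithm by $\log2$, and \eqref{eq:sigma} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show by induction that for a constant $C_0$, all levels $T$ with $\log T\le4\pi(1-\varepsilon)N$, all $p\in I_T$ and all $k\le k_*+1$,
\begin{equation}\label{eq:ind}
\Prob_p[\text{a cell of level $T$ is not $k$-good}]\le N^{C_0k}e^{-2(\log N)^3}.
\end{equation}
The right side is at most $e^{-(\log N)^3}$, so \eqref{eq:ind} supplies references.

\begin{cla}\label{cla:asy}
Suppose \eqref{eq:ind} holds up to level $T$, and $|p-\frac1N|\le\frac2T$. Then, uniformly over powers of two $t\in[N^{1+2\delta},TN^{1/2}]$,
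\[
\theta(t)=1-\frac{\log t}{4\pi N}+o(1),\qquad\sigma(t)=\theta(t)+o(1),\qquad\beta(t)\ge\kappa_0,
\]
where $\kappa_0>0$ depends only on $\varepsilon$.
\end{cla}
\begin{proof}
The density $p$ is obtained by sprinkling from the reference $(1/p,0)$, and also from a reference at each level $U\le T/4$. The first has $\theta_T=1$ and $D=1+o(1)$. Boundedly many overlapping applications of \eqref{eq:crude} show that $\sigma$, $\theta$ and $\beta$ are $1+o(1)$ for $t\le N^{10}$. Beyond this, apply \eqref{eq:sigma}--\eqref{eq:beta} at each of the $O(N)$ remaining scales. The errors add up to $O(N^{-c})$. Thus $\sigma(t)=1-\frac{\log t}{4\pi N}+o(1)\ge\varepsilon/2$, the ratio $\theta/\sigma$ stays $1+o(1)$, and $\beta\ge\frac12e^{-8/\varepsilon}$.
\end{proof}

Fix $\kappa=\kappa_0/10$. Let $T'$ be the next level and $p\in I_{T'}$. If $T'\le8N^{1+2\delta}$, then \eqref{eq:ind} follows from Proposition \ref{prop:step} with the reference $(1/p,0)$. Otherwise let $T$ be the largest level with $T\le N^{-\delta}T'$, and define $q\in I_T$ by \eqref{eq:p}. Claim \ref{cla:asy} for $p$ and \eqref{eq:crude} give $D=1+o(1)$. Claim \ref{cla:asy} for $q$ gives the other assumption of Proposition \ref{prop:step}.

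For each of the $N^C$ cells $S$ of levels in $[N^{-7}T,T]$, let $\omega^S$ be obtained from $\omega$ by resampling the square of side $3\Lambda^6$ around $S$. Whether $S$ is good in $\omega$ is independent of $\omega^S$. Therefore
\[
\Prob[\text{for some $S$, $S$ is not good in $\omega$ and $\omega^S$ is not regular}]\le N^Ce^{-2(\log N)^3}.
\]
If all these cells are good, then $\omega$ itself is regular, outside an event of probability $e^{-c\Lambda}$. By the induction hypothesis, $\omega$ thus has grade $k$ except with probability $N^{C+C_0k}e^{-2(\log N)^3}$. For $C_0=C+1$, Proposition \ref{prop:step} gives \eqref{eq:ind} for $T'$ and $k+1$. This completes the induction.

Now take $N=1/p$. Claim \ref{cla:asy} gives the second limit in the theorem for $N^2\le t\le e^{4\pi(1-\varepsilon)N}$. Since $\theta$ is monotone and $\varepsilon$ is arbitrary, it holds uniformly in $t$.

An $n$-bounded trajectory has at most $Cn^2$ edges, so $\Prob_p[\mathcal E_n]\le\Prob_p[\tau\le Cn^2]$. Conversely, let $N^3\le n\le e^{2\pi(1-\varepsilon)N}$, and let $T$ be the largest level with $T\le n^2/N^2$. If the cell at the origin is good and $\tau\le T$, then (G1) bounds the diameter of $L(\omega)$ by $\Lambda^2\sqrt{NT}=o(n)$. So $\Prob_p[\mathcal E_n]\ge\Prob_p[\tau\le T]-o(1)$. Both bounds equal $\frac{p\log n}{2\pi}+o(1)$, and monotonicity in $n$ finishes the proof.
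\end{proof}

\appendix
\section{Estimates for the walk}\label{app}
We use Nash's method and a resampling estimate of the kind common in quantitative homogenization (see e.g.\ \cite{GO}). Norms are taken with respect to $\mu$. Let $\Pi_r$ denote averaging over the dyadic squares of side about $r\ge1$.

\begin{lemma}\label{lem:nash}
Let $\Omega$ be a set of live edges with mass at least $\kappa/2$ in each cell, on which the bound in (G6) holds. Let $Q_\Omega$ be the restriction of $Q$ to $\Omega$, and put $\mathcal D(f)=\|f\|_2^2-\|Q_\Omega f\|_2^2$. Then on $\Omega$,
\begin{equation}\label{eq:poin}
\|f-\Pi_rf\|_2^2\le C\Lambda^9r^2\mathcal D(f),
\end{equation}
and $Q_\Omega^n(x,y)\le C\Lambda^9\mu(y)/n$ for $\Lambda^{10}\le n\le N^4$.
\end{lemma}
\begin{proof}
By double stochasticity, $\mathcal D(f)\ge\sum_x\mu(x)\operatorname{Var}_{Q(x,\cdot)}f$. By (G6) this is at least $c\Lambda^{-9}$ times the sum, over pairs of adjacent cells, of the variance of $f$ on the part of $\Omega$ in their union. The Poincar\'e inequality for a square grid gives \eqref{eq:poin}, and likewise for $Q^*$.

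A return to an edge requires a jump or more than $R$ steps, so $Q(x,y)\le CN\mu(y)$. Let $w_n$ be the squared $L^2$ norm of the density after $n$ steps. Then $w_1\le CN$. Since $\|\Pi_rf\|_2^2\le C\|f\|_1^2/r^2$, optimizing $r$ gives $w_n-w_{n+1}\ge c\Lambda^{-9}\min\{w_n,w_n^2\}$ as long as $w_n\ge N^{-5}$. Thus $w_n\le C\Lambda^9/n$ for $\Lambda^{10}/3\le n\le N^4$. The same holds in reverse, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:walk}]
The first bound in (a) is Lemma \ref{lem:nash}. By (G1), a $Q$-step has exponential tails on the scale $\Lambda^2$. By Hoeffding's inequality for finite-range dependent fields, whp every square $S$ of side $r\ge1$ made of cells satisfies
\begin{equation}\label{eq:lln}
\int_SF\,d\mu=2\theta_Tr^2\overline F+O(\Lambda^Cr)
\end{equation}
for each of our local functions $F$, where $\overline F$ is its mean on live edges.

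Let $b(x)=\E_x[Y_1-Y_0]$. Put $K=N^\zeta$, with $\zeta\le\delta/100$ chosen below, and $n_k=\lceil N^{\delta/20}K^k\rceil$. We prove by induction, until $n_k$ first exceeds $N^3$, that
\begin{equation}\label{eq:drift}
\|Q^{n_k}b\|_\infty\le a_k:=2N^{-\delta/4}(\Lambda^{C}/K)^k .
\end{equation}
For $k=0$ this follows from (G8). Assume it up to $k$.

\emph{Step 1: a martingale.} Put $\chi_k=\sum_{i<n_k}Q^ib$ and $\phi_k(x)=x+\chi_k(x)$. Since $\|Q^ib\|_\infty$ decreases in $i$,
\begin{equation}\label{eq:tail}
\sum_{\Lambda\le i\le n_{k+1}}\|Q^ib\|_\infty\le N^{-\delta/6}.
\end{equation}
Thus $|\chi_k|\le\Lambda^4$. As $Q\phi_k-\phi_k=Q^{n_k}b$, the process $\phi_k(Y_n)$, $n\le n_{k+1}$, is a martingale up to a total drift of at most $1$. In particular $|Y_n-Y_0|\le\Lambda^C\sqrt n$ whp. By \eqref{eq:tail}, the covariance matrix of one increment is within $N^{-\delta/7}$ of a local function that does not depend on $k$. By rotation symmetry the mean of this function is a multiple of the identity, which we call $DI$.

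\emph{Step 2: a local limit theorem.} Let $u_i$ be the density of $Y_i$ started from $x$. The proof of Lemma \ref{lem:nash}, \eqref{eq:poin} and the displacement bound give
\begin{equation}\label{eq:flat}
\sum_{l\ge i}\mathcal D^*(u_l)\le\Lambda^C/i,\qquad\|u_i-\Pi_ru_i\|_1\le\Lambda^Cr\sqrt{i\,\mathcal D^*(u_i)}+e^{-c\Lambda}
\end{equation}
for $\max\{\Lambda^{10},r^2\}\le i\le n_{k+1}$.

Let $n_0/2\le n\le n_{k+1}$ and $h=\lfloor\sqrt n\rfloor$. Sum \eqref{eq:flat} over $i\le h$ with $r=h^{1/4}$, and use \eqref{eq:lln}. From every start, the martingale increment over $h$ steps then has covariance $h(DI+O(N^{-c}))$. Since $u_h\le\Lambda^C/h$, this forces $D\ge\Lambda^{-C}$. Lindeberg's replacement method, applied to these increments, gives
\[
\E_xf\big((Y_n-x)/\sqrt n\big)=\int f\,\Gamma_D+O(N^{-c})
\]
whenever the first three derivatives of $f$ are bounded by $1$.

Take $c'$ much smaller than $c$, and $r=N^{-c'}\sqrt n$. Smoothing indicators of squares and using \eqref{eq:lln}, we find that $\Pi_ru_n$ is within $N^{-c'/2}$ of $\Gamma_{Dn}(\cdot-x)/(2\theta_T)$ in $L^1$. For $n\ge n_0$, some $i\in[(1-N^{-c'})n,n]$ has $\mathcal D^*(u_i)\le\Lambda^CN^{c'}/n^2$. By \eqref{eq:flat}, $u_i$ itself is then within $\Lambda^CN^{-c'/2}$ of this Gaussian. By double stochasticity and the displacement bound, $n-i$ further steps change the Gaussian by at most as much. Hence
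\begin{equation}\label{eq:tv}
\big\|u_n-\Gamma_{Dn}(\cdot-x)/(2\theta_T)\big\|_1\le N^{-c_2},\qquad n_0\le n\le n_{k+1},
\end{equation}
where $c_2>0$ does not depend on $k$ or $\zeta$. We fix $\zeta=\min\{c_2,\delta/100\}$.

\emph{Step 3: decay of the drift.} Let $g=Q^{n_k}b$. The sum of $g$ over the torus equals that of $b$, which is $T-1$ times the sum of the live edges regarded as vectors. This vanishes, because all the edges of the torus sum to zero and so do those of each dead trajectory.

Let $s=\Lambda^C\sqrt{n_k}$. Define $\tilde g(y)$ as $g(y)$ for the walk killed at distance $s$ from $y$. Set it to zero if $y$ is dead, if (G1) fails within that distance, or if its modulus exceeds $2a_k$. This field has range of dependence $O(s)$, and by rotation symmetry it has mean zero over a period of the lattice. On the event obtained so far, $\tilde g=g+O(e^{-c\Lambda})$. Therefore
\[
\E\Big|\int\tilde g\,d\mu\Big|^2\le N^Ce^{-(\log N)^3}.
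\]

Put $l=n_{k+1}-n_k$ and $f=\Gamma_{Dl}(\cdot-x)$. The mean of $\int f\tilde g\,d\mu$ is $O(a_k/N)$. Reveal $\omega$ in blocks of side about $s$, with centres $z_i$. Let $\Delta_i$ and $\Delta_i^0$ be the martingale differences of $\int f\tilde g\,d\mu$ and $\int\tilde g\,d\mu$. Each depends on boundedly many nearby blocks, and
\[
|\Delta_i|\le\Lambda^Ca_ks^2/l,\qquad|\Delta_i-f(z_i)\Delta^0_i|\le Ca_ks^3\sup_{|y-z_i|\le Cs}|\nabla f(y)| .
\]
It follows that $\sum_i\E|\Delta_i|^2\le(\Lambda^Ca_ks^2/l)^2$. Split the blocks into boundedly many independent families and apply Bernstein's inequality. Whp $|\int f\tilde g\,d\mu|\le\Lambda^Ca_k/K$ for all $x$ in a fine net, and hence for all $x$. With \eqref{eq:tv} this gives $\|Q^lg\|_\infty\le\Lambda^Ca_k/K$, which is \eqref{eq:drift} for $k+1$.

\emph{Step 4: conclusion.} The reversed walk has the same $D$ up to $O(N^{-c})$, since both describe the same stationary mean square displacement. Convolving \eqref{eq:tv} with its reversal, and using Lemma \ref{lem:nash} for the errors, gives (a). For (b), take $\phi=Q\phi_k$ with the last $k$ and use \eqref{eq:Q}.

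Each $F$ in (c) satisfies $\|Q^{2n_0}F\|_\infty\le N^{-c}$. For local functions this follows from \eqref{eq:lln} and \eqref{eq:tv}. By \eqref{eq:tail}, $\chi$ and $\chi^*$ are within $N^{-c}$ of local functions of mean zero. Also $TQ(P|\phi|^2-|P\phi|^2)$ is within $N^{-c}$ of the trace of the covariance in Step 1. The bound on the $\mu$-average follows at once.

Finally, put $w=\sum_{i=1}^{2n_0}Q^iF$. Then $(T-1)(P-1)w=Q^{2n_0}F-F$ by \eqref{eq:Q}. So the sum of $F/(T-1)$ along the walk is $O(N^{-c}n+\|w\|_\infty)$ plus a martingale. This martingale has increments at most $2\|w\|_\infty$ and variance at most $4\|w\|_\infty^2/T$ per step. Since $\|w\|_\infty\le\Lambda^CN^{\delta/20}$ and $n\ge N^\delta$, Freedman's inequality gives (c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BOC} E. J. Beamond, A. L. Owczarek and J. Cardy. Quantum and classical localisation and the Manhattan lattice. \emph{J. Phys. A} 36 (2003), 10251--10267.
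\bibitem{BK} J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} 142 (1991), 345--420.
\bibitem{Cardy} J. Cardy. Quantum network models and classical localization problems. arXiv:1004.3198.
\bibitem{EGH} D. Elboim, A. Gloria and F. Hern\'andez. Diffusivity of the Lorentz mirror model in high dimensions. Preprint, 2025.
\bibitem{ES} D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. Preprint, 2022.
\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011), 779--856.
\bibitem{GH} J. Gu and Q. Hao. Boundary parity in the mirror model on the Manhattan lattice. arXiv:2609.19498.
\bibitem{LY} X. Lai and F. Yang. Localization lengths for two-dimensional random band matrices: exponential lower bounds. arXiv:2609.24426.
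\bibitem{Li} L. Li. On the Manhattan pinball problem. arXiv:2006.10797.
\bibitem{LiCyl} L. Li. Polynomial bound for the localization length of Lorentz mirror model on the 1D cylinder. arXiv:2010.05900.
\bibitem{OAI} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, 2026, github.com/openai/math.
\bibitem{Ryan} K. Ryan. The Manhattan and Lorentz mirror models: a result on the cylinder with low density of mirrors. arXiv:2010.03609.
\bibitem{SFBN} T. Senthil, M. P. A. Fisher, L. Balents and C. Nayak. Quasiparticle transport and localization in high-$T_c$ superconductors. \emph{Phys. Rev. Lett.} 81 (1998), 4704--4707.
\bibitem{Spencer} T. Spencer. Duality, statistical mechanics, and random matrices. \emph{Current Developments in Mathematics} 2012, 229--260.
\bibitem{SZ} A.-S. Sznitman and O. Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} 164 (2006), 455--567.
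\end{thebibliography}

\end{document}
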